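\documentclass[12pt]{amsart}
\usepackage{amssymb,times}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\scal}{scal}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\MSpin}{\mathit{MSpin}}
\newcommand{\ko}{\mathit{ko}}

\begin{document}

\title{Finite two-groups and positive scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every finite $2$-group $G$ we prove the Gromov--Lawson--Rosenberg
conjecture in all sufficiently high dimensions: a closed spin manifold with
fundamental group $G$ and of dimension at least $n(G)$ has a metric of
positive scalar curvature if and only if its Rosenberg index vanishes.

In high dimensions congruent to $0$ or $3$ modulo $4$, such a manifold
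therefore has a metric of positive scalar curvature whenever its universal
cover has one.
\end{abstract}

\maketitle

\section{Introduction}

By the work of Gromov--Lawson~\cite{GL} and Stolz~\cite{St1}, the index of
the Dirac operator is the only obstruction to positive scalar curvature on a
simply connected closed spin manifold of dimension $n\geq 5$. For a spin
manifold $M$ with finite fundamental group $G$ there is the finer index
$\alpha(M)\in KO_n(\R G)$ of Rosenberg~\cite{Ro}.
Rosenberg--Stolz~\cite{RS} showed that it is the only obstruction stably. If
$\alpha(M)=0$, then $M\times J^k$ has a metric of positive scalar curvature
for some $k$, where $J$ is a Bott manifold, that is, a simply connected spin
$8$-manifold with $\hat A(J)=1$. The following conjecture says that no
stabilization is needed.

\begin{conj}[Gromov--Lawson--Rosenberg]\label{conj}
A closed connected spin manifold $M$ of dimension $\geq 5$ with finite
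fundamental group admits a metric of positive scalar curvature if and only
if $\alpha(M)=0$.
\end{conj}

For groups of odd order the condition only concerns the universal cover. It
is known to suffice for cyclic groups~\cite{Ro}, and for elementary abelian
groups in dimensions greater than the rank~\cite{BR,Ha1}; see~\cite{Ha2} for
the non-spin analog. The prime $2$ is different.
B\'erard~Bergery~\cite{BB} found that positive scalar curvature need not
descend along double covers, and at this prime spin bordism is not complex
oriented. The conjecture was proved by Botvinnik--Gilkey--Stolz~\cite{BGS}
for groups with periodic cohomology, and it has been verified for some
$2$-groups of rank two, such as the semi-dihedral group of order
$16$~\cite{MR}. These proofs calculate the connective $K$-homology of the
group, and then realize it by explicit manifolds. Such calculations are not
available for general $2$-groups.

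In this paper we prove that for \emph{every} finite $2$-group $G$,
Conjecture~\ref{conj} holds in all dimensions $n\geq n(G)$. This is
Theorem~\ref{t:main}. The same follows for all finite groups whose odd Sylow
subgroups are cyclic or elementary abelian. We also remove the stabilization
in high dimensions for a class of infinite groups with $2$-torsion. Our
argument does not give an explicit value for $n(G)$, and we do not treat
general groups of odd order.

The result contrasts with dimension four. There LeBrun~\cite{LB} and
Hanke--Kotschick--Wehrheim~\cite{HKW} used Seiberg--Witten theory to find
manifolds without positive scalar curvature whose universal covers have it.
The examples of~\cite{HKW} include spin manifolds of vanishing index for all
non-trivial cyclic and quaternionic $2$-groups.

Instead of calculating bordism groups, we show that the spin bordism of $BG$
modulo manifolds of positive scalar curvature is finitely generated under
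multiplication by $J$. To do this we trade a closed manifold mapping to $BG$
for a manifold mapping to a fixed finite complex, at the price of a boundary
on which $SO(3)$ acts. Section~\ref{s:cycles} discusses such manifolds, and
shows that Stolz's theorem on $\HH P^2$-bundles applies to them. The trade is
carried out for central involutions in Section~\ref{s:central}, using
families of Milnor hypersurfaces, and for cyclic groups in
Section~\ref{s:cyclic}. In Section~\ref{s:main} we reduce to these two cases.

Shrinking the orbits of a non-abelian group to create positive scalar
curvature goes back to Lawson--Yau~\cite{LY}. Our manifolds with corners are
close to the Baas--Sullivan manifolds used by Jung, F\"uhring~\cite{Fu} and
Hanke~\cite{Ha2}. The reduction in Section~\ref{s:main} follows the pattern
of Quillen~\cite{Q} and Duflot~\cite{Du}, and relies on a theorem of
Mathew--Naumann--Noel~\cite{MNN}.

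\section{Manifolds with symmetric boundary}\label{s:cycles}

We write $\Omega_*$ for spin bordism, $K$ for $SO(3)$, and $Y_{hL}$ for the
Borel construction of an $L$-space $Y$.

Let $R_n(X)$ be Stolz's relative bordism group, see~\cite{RS2}. Its elements
are represented by compact spin $n$-manifolds over $X$ with a metric of
positive scalar curvature on the boundary. Such a manifold represents zero if
it is bordant, relative to the boundary, to one over which the metric extends
with positive scalar curvature, as a product near the boundary. Only the
isotopy class of the boundary metric matters. The natural map
$$
\rho\colon\Omega_*(X)\longrightarrow R_*(X)
$$
is $\Omega_*$-linear, and its kernel consists of the classes represented by
manifolds of positive scalar curvature. Put $\Lambda=\Z_{(2)}[J]$. We call
$X$ \emph{tame} if the image of $\rho$, localized at $2$, is a finitely
generated $\Lambda$-module.

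A \emph{cycle} over $X$ is a compact spin manifold with corners $M$, with a
map to $X$, whose boundary is the union of faces $F_1,\dots,F_r$ meeting like
coordinate hyperplanes, together with a smooth action of a copy $K_j$ of $K$
on each $F_j$. We require that on each $F_I=\bigcap_{j\in I}F_j$ these
combine to an action of $K_I=\prod_{j\in I}K_j$ with finite isotropy groups.
Bordisms of cycles are defined in the same way.

After rounding the corners and extending the actions over collars,
$\partial M$ is covered by open sets $U_j\supset F_j$ such that $K_I$ acts on
$U_I=\bigcap_{j\in I}U_j$. A metric $g$ on $\partial M$ is \emph{adapted} if
on each $U_I$ it has the form
$$
g=h+\sum_{j\in I}c_j^2|\theta_j|^2 \ ,
$$
where $(\theta_j)$ is a connection form for the action, $h$ is pulled back
from the orbifold $U_I/K_I$, and the $c_j$ are positive constants. The
$K_j$-orbits then have constant scalar curvature $s_j>0$. Choose functions
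$\phi_j\colon\partial M\to[0,1]$, supported in $U_j$ and invariant under all
the actions, with $\max_j\phi_j=1$ everywhere. Such metrics and functions are
constructed by descending induction on $I$, and the same induction joins any
two choices by a path.

Let $g_T$ be obtained from $g$ by multiplying $\theta_j$ by
$f_j=e^{-T\phi_j}$. By O'Neill's formulas its scalar curvature on $U_I$ is
\begin{multline*}
\scal_h+\sum_j\Big(s_jf_j^{-2}-\tfrac14c_j^2f_j^2|R^{\theta_j}|^2
-6\Delta\log f_j-3|d\log f_j|^2\Big)\\
-9\Big|\sum_j d\log f_j\Big|^2 \ ,
\end{multline*}
at points which lie in no further $U_j$. Comparing with $T=0$, we obtain for
$T\geq 0$
\begin{equation}\label{est}
\scal_{g_T}\geq\scal_g+(e^{2T}-1)\min_js_j
-C_r\sum_j\big(T|\Delta\phi_j|+T^2|d\phi_j|^2\big) \ .
\end{equation}
Thus $g_T$ has positive scalar curvature for large $T$, and its isotopy class
does not depend on the choices. We denote the class of $(M,g_T)$ by
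$\rho(M)\in R_*(X)$. The construction also applies to the union of the faces
of a bordism, so $\rho(M)$ is a bordism invariant of cycles. It is clearly
$\Omega_*$-linear.

For cycles with one face we shall use two evident relations. If two cycles
are glued along invariant codimension zero submanifolds of their boundaries,
the result is bordant to the disjoint union. If the action extends over $M$
with finite isotropy groups, then $\rho(M)=0$.

\begin{lem}\label{l:null}
Let $M$ be a cycle. Assume that for all large $S$ there is a metric $g^S$ on
$M$ which is a product near $\partial M$ and adapted on $\partial M$, such
that
$$
\scal_{g^S}\geq ce^{2S} \ ,\quad s_j\geq c \ ,\quad |d\phi_j|\leq C \ ,
\quad |\Delta\phi_j|\leq Ce^S \ ,
$$
with positive constants $c$ and $C$ independent of $S$. Then $\rho(M)=0$. If
$M$ has only one face, it suffices to have a single metric of positive scalar
curvature which is a product near $\partial M$ and adapted on $\partial M$.
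\end{lem}
\begin{proof}
By~\eqref{est}, the scalar curvature of $g^S_T$ is at least
$$
ce^{2S}+c(e^{2T}-1)-C'(Te^S+T^2)\geq\tfrac c2e^{2S}+c(e^{2T}-1)-C''T^2 \ .
$$
For large $S$ this is positive for all $T\geq 0$. So the metric defining
$\rho(M)$ is isotopic to one which extends over $M$. For one face take
$\phi_1=1$.
\end{proof}

Let $M^*$ be the space obtained from $M$ by collapsing the $K_I$-orbits in
each $F_I$. A principal $PSp(3)$-bundle over $M^*$ gives an $\HH P^2$-bundle
over $M$, whose total space is again a cycle. Scaling the fibers of a
connection metric by $e^{-S}$, we see from Lemma~\ref{l:null} that $\rho$
vanishes on such total spaces. This will be combined with the following
theorem.

\begin{prop}[Anderson--Brown--Peterson~\cite{ABP}, Stolz~\cite{St2}]\label{p:stolz}
After localization at $2$, the orientation $\MSpin\to\ko$ has a right inverse
$s$. Moreover, the transfer $\MSpin\wedge\Sigma^8BPSp(3)_+\to\MSpin$ for
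$\HH P^2$-bundles lifts to a split surjection of spectra onto the fiber of
$\MSpin\to\ko$.
\end{prop}

These splittings are only maps of spectra, not of $\MSpin$-modules. To apply
them to a family of cycles, we must identify its bordism groups with the spin
bordism of some spectrum. The families we need are all of the following kind.
One prescribes a space $Y$ to which the cycles map, equivariantly on the
faces, and possibly some further equivariant maps to vector spaces. One also
prescribes a virtual spin bundle $\Theta$ on $Y$, with actions on its
pullbacks to the faces, such that $TM-\Theta$ is the pullback of a virtual
bundle $\xi$ on $M^*$. Finally, one requires that the spin structure come from
a spin structure on $\xi$.

Given such a family, define \emph{framed} cycles by asking for a stable
trivialization of $\xi$ instead. A map from $M^*$ to a manifold can be made
transverse to a submanifold, one stratum at a time, and the preimage is a
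cycle of the same kind. Hence the bordism groups of framed cycles with a map
$M^*\to A$ form a homology theory in $A$. We call its spectrum $Q$ the
\emph{framed model} of the family. By the Pontryagin--Thom construction,
$\Omega_*(Q)=Q_*(\MSpin)$ is the bordism group of the original family, and
the transfer in Proposition~\ref{p:stolz} forms $\HH P^2$-bundles as above.
Removing the strata one at a time gives the usual exact
sequences~\cite{CF}. Thus $Q$ has a finite filtration whose quotients are
Thom spectra over the spaces which classify the strata of $M^*$. Closed
manifolds over $X$ are the special case $Q=\Sigma^\infty X_+$.

From now on, until the end of the proof of Proposition~\ref{p:tame}, all
homology and bordism groups are localized at $2$. The ring $\Lambda$ acts on
$\ko$-homology through the Bott element $\beta$.

\begin{prop}\label{p:ko}
For a family with framed model $Q$, the map $\rho$ factors through the
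surjection $\Omega_*(Q)\to\ko_*(Q)$. If $Q$ is a finite spectrum, the image
of $\rho$ is a finitely generated $\Lambda$-module.
\end{prop}
\begin{proof}
By Proposition~\ref{p:stolz}, the map is onto, and its kernel consists of
$\HH P^2$-bundles. For finite $Q$ the module $\ko_*(Q)$ is finitely
generated, because $\Lambda$ is Noetherian.
\end{proof}

In particular, $X$ is tame if there are maps $X_i\to X$ from finitely many
tame spaces such that $\bigoplus\ko_*(X_i)\to\ko_*(X)$ has finitely generated
cokernel.

\section{Central involutions}\label{s:central}

In this section $Y$ is a $K^r$-space. We regard it as an $Sp(1)^r$-space on
which the center acts trivially, and put $X=Y_{hSp(1)^r}$. We call a cycle
over $Y$ \emph{free} if it has $r$ faces, each $K_I$ acts freely on $F_I$,
and the map $F_j\to Y$ is $K_j$-equivariant for all $j$.

\begin{prop}\label{p:trade}
For every closed spin manifold $M$ over $X$ there is a free cycle $M'$ over
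$Y$ with $\rho(M)=\rho(M')$ in $R_*(X)$.
\end{prop}
\begin{proof}
Let $X_i$ be the Borel construction of $Y$ for the last $r-i$ factors, so
that $X=X_0\supset X_1\supset\dots\supset X_r=Y$. Suppose that $M$ is a cycle
over $X_{i-1}$ with $i-1$ faces, on which the actions are free and the map is
equivariant. We replace it by a cycle of the same kind over $X_i$ with $i$
faces. All choices below are made invariant on the existing faces, by making
them on the quotient manifolds first.

The map to $X_{i-1}$ amounts to a principal $Sp(1)$-bundle $P\to M$ with an
equivariant map $P\to X_i$. Let $W$ be the associated quaternionic line
bundle, and let $N$ be the zero set of a generic section. Outside a tubular
neighborhood of $N$ the section trivializes $P$, and so deforms the map into
$X_i$.

Choose a generic section $v$ of $W|_N$, and a function $\chi$ on $[-1,1]$
which is $1$ near $0$ and vanishes near $\pm1$. Then
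$\sigma=(\chi(t)v,t)$ is a section of $W\oplus\R$ over $N\times[-1,1]$
transverse to zero. Inside the real projective bundle of $W\oplus\R$ consider
the hypersurface
$$
\Pi=\{(n,t,[w:x])\mid\chi(t)\langle v(n),w\rangle+tx=0\} \ .
$$
It is the transverse zero set of a section of the tautological line bundle
$\ell$. Therefore $T\Pi$ is stably isomorphic to $TN\oplus(\ell\otimes W)$.
As $\ell\otimes W$ is a quaternionic line bundle, $\Pi$ is spin.

The center of $Sp(1)$ acts trivially on $X_i$. Hence the principal bundle of
$\ell\otimes W$, which is $P$ twisted by a double covering, still maps
equivariantly to $X_i$. This defines a map $\Pi\to X_{i-1}$. The section $w$
of $\ell\otimes W$ vanishes exactly on the copy $\{w=0,\ t=0\}$ of $N$. Near
this copy $\ell$ is trivialized by $x$, and all the data agree with those
near $N\subset M$. Over each end $t=\pm1$ the hypersurface is the projective
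bundle of $W|_N$. This is the principal $K$-bundle $(P|_N)/\pm1$, and the map
to $X_i$ determined by the section $w$ is the given equivariant one. We let
these two ends be the face $F_i$.

Remove the tubular neighborhoods of $N$ from $M$ and from $-\Pi$, and glue
the remainders. The result $M'$ is bordant to $M\sqcup-\Pi$ over $X_{i-1}$.
It carries a nowhere vanishing section, so it is a cycle over $X_i$ of the
required kind. It remains to show that $\rho(\Pi)=0$.

Choose a metric on $N\times[-1,1]$ for which the derivative of $\sigma$ is an
isometry on the normal spaces of its zero set. We take it to be a product
near the rounded boundary, and adapted to the actions of
$K_1,\dots,K_{i-1}$. Choose a connection on $P$ which descends to the
quotients of the faces. Give the projective bundle the connection metric with
round fibers of radius $e^{-S}$, and let $g^S$ be the induced metric on
$\Pi$. It is a product near $\partial\Pi$, and adapted to all $i$ faces.

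Rescale lengths by $e^S$ and let $S\to\infty$. Around points whose rescaled
distance from the zero set of $\sigma$ tends to infinity, the hypersurface
converges smoothly to $\R^m\times\R P^3\subset\R^m\times\R P^4$, which has
scalar curvature $6$. Around points at bounded distance it converges to
$\R^{m-5}\times H$, where
$$
H=\{(e,[u])\in\R^5\times\R P^4\mid\langle e,u\rangle=0\} \ .
$$
Put $\kappa=1/(1+|e|^2)$. The unit normal of $H$ is $\sqrt\kappa\,(u,e)$, and
the ambient Ricci curvature in this direction is $3(1-\kappa)$. The principal
curvatures are $\pm\sqrt\kappa$, three times each, and $\pm\kappa$. The Gauss
equation gives
$$
\scal_H=12-6(1-\kappa)-6\kappa-2\kappa^2=6-2\kappa^2\geq4 \ .
$$
It follows that $\scal_{g^S}\geq3e^{2S}$ for large $S$, and that the second
fundamental form of $\Pi$ is $O(e^S)$. If the $\phi_j$ are pulled back from
the base, their gradients are therefore bounded, and their Laplacians are
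$O(e^S)$. Now Lemma~\ref{l:null} gives $\rho(\Pi)=0$.
\end{proof}

Free cycles have a framed model. Let $\Theta$ be the trivial bundle with
fiber $\mathfrak k_1\oplus\dots\oplus\mathfrak k_r$. On a component of $F_j$
the action of $K_j$ either lifts to the spin structure of $M$, or it does
not. We give the component the sign $+$ or $-$ accordingly, and let $K_j$ act
on $\mathfrak k_j$ trivially in the first case, and by the adjoint
representation in the second. As the adjoint representation is not spin, in
both cases the action lifts to the spin structure of $TM-\Theta$. Since the
actions are free, this bundle descends to $M^*$ with its spin structure. For
framed cycles the signs are part of the data. The filtration quotients of the
framed model are Thom spectra over the spaces $Y_{hK_I}$, one for each $I$
and each choice of signs.

\begin{prop}\label{p:elem}
If $K^r$ acts freely on a compact manifold $Y$, then $Y_{hSp(1)^r}$ is tame.
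\end{prop}
\begin{proof}
The spaces $Y_{hK_I}\simeq Y/K_I$ are finite complexes, so the framed model
is finite. Apply Propositions~\ref{p:trade} and~\ref{p:ko}.
\end{proof}

\section{Cyclic isotropy groups}\label{s:cyclic}

For $r=1$ we also need the following extension of Proposition~\ref{p:elem}.

\begin{prop}\label{p:cyclic}
If $K$ acts on a compact manifold $Y$, and all isotropy groups are cyclic
$2$-groups, then $Y_{hSp(1)}$ is tame.
\end{prop}

Now the framed model for free cycles is infinite. We shall pass to finite
ones by allowing larger and larger isotropy groups on the boundary.

Let $\Gamma=O(2)\subset K$, and let $C_i\subset SO(2)$ be the subgroup of
order $2^i$. Put $Z=Y^{C_1}$ and $Z_j=Z^{C_j}$. The set of points of $Y$ with
non-trivial isotropy is $K\times_\Gamma Z$, and the isotropy groups of $Z$
are among the $C_i$. Let $d$ be the determinant representation of $\Gamma$.
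Let $V_i$ be the two-dimensional representation in which rotation by
$\vartheta$ acts as rotation by $2^{i-1}\vartheta$. Then $C_{i-1}$ acts
trivially on $V_i$, and a generator of $C_i$ acts as $-1$. We have
$\mathfrak k=V_1\oplus d$ and $T(K/\Gamma)=V_1$, where a representation of
$\Gamma$ is identified with the $K$-bundle it induces.

Fix $j\geq0$ and a virtual representation
$$
\Theta=V_1+m_0d+\sum_{i\geq1}m_iV_i \ ,\qquad m_1,\dots,m_j\geq2 \ ,
$$
with a spin structure on the underlying virtual bundle over $K/\Gamma$. Put
$W_i=V_i^{\oplus m_i}$ whenever $m_i\geq 2$, and
$U=W_1\oplus\dots\oplus W_j$. A \emph{cycle of type} $(j,\Theta)$ is a cycle
$M$ over $K\times_\Gamma Z_j$ with one face, on which the map is equivariant,
so that $\partial M=K\times_\Gamma A$, together with a $\Gamma$-map
$z=(z_1,\dots,z_j)\colon A\to U$, subject to two conditions:
\begin{enumerate}
\item For each $i\leq j$, zero is a regular value of $(z_1,\dots,z_i)$ with
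preimage $A^{C_i}$. Moreover, $A^{C_{j+1}}$ is empty.
\item The spin structure of $TM-\Theta$ descends to $M^*$.
\end{enumerate}
To explain the second condition, note that on the boundary $TM-\Theta$ is
stably the difference of $TA-U$ and a virtual representation of
$\Gamma/C_j$. By the first condition, $dz\colon TA\to U$ is at each point an
isomorphism on the non-trivial summands of the isotropy representations.
Cancelling these summands, we obtain a virtual bundle $\xi$ on $M^*$. The
second condition means that the action lifts to the spin structure, and that
after the cancellation the isotropy groups act trivially on it.

The filtration quotients of the framed model $Q(j,\Theta)$ are Thom spectra
over the spaces
\begin{equation}\label{strata}
K\times_\Gamma Z_j \ ,\qquad (Z_j\times S(W_i))/\Gamma\quad(1\leq i\leq j) \ ,
\qquad (Z_j)_{h(\Gamma/C_j)} \ .
\end{equation}
They correspond to the interior, to $A^{C_{i-1}}\setminus A^{C_i}$, and to
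$A^{C_j}$. Here we used that $\Gamma/C_{i-1}$ acts freely on
$Z_j\times S(W_i)$. Only the last space in~\eqref{strata} can fail to be a
finite complex.

Assume now that $m_{j+1}\geq2$, and write $W=W_{j+1}$. We call a cycle of
type $(j+1,\Theta)$ \emph{small} if $A^{C_{j+1}}$ is empty.
By~\eqref{strata}, small cycles have a finite framed model.

Let $M$ be a cycle of type $(j,\Theta)$ which maps to
$K\times_\Gamma Z_{j+1}$. The group $\Gamma/C_j$ acts freely on $A^{C_j}$.
Hence there is a $\Gamma$-map $u\colon A\to W$ such that zero is a regular
value of $(z,u)$. Let $P\subset A^{C_j}$ be its preimage, let $c$ be the
central involution of $\Gamma/C_j$, and put
$$
\lambda(M)=K\times_\Gamma\big(P/c\times D(U\oplus W)\big) \ .
$$
This maps to $K\times_\Gamma Z_{j+1}$, because $c$ acts trivially on
$Z_{j+1}$. As $\Theta-V_1-U-W$ is a virtual representation of
$\Gamma/C_{j+1}$, the bundle $T\lambda(M)-\Theta$ is stably the pullback of
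the restriction of $\xi$ to $P/\Gamma$. If we retain the action only on the
boundary, $\lambda(M)$ becomes a small cycle of dimension $\dim M-1$.

\begin{lem}\label{l:step}
If $\lambda(M)$ bounds as a small cycle, then there are cycles $M_+$ of type
$(j+1,\Theta)$ and $M_-$ of type $(j+1,\Theta+V_{j+2}-d)$ such that
$\rho(M)=\rho(M_+)+\rho(M_-)$.
\end{lem}
\begin{proof}
We first construct a handle to be attached to $M$. Choose a $\Gamma$-map
$v\colon P\to W$ with zero as a regular value, and take $\chi$ as in the
proof of Proposition~\ref{p:trade}. Let $E_0$ be the quotient of
$P\times[-1,1]\times D(W\oplus\R)$ by the free involution
$$
(p,t,w,x)\longmapsto(cp,t,w,-x) \ ,
$$
and let $\ell$ be the associated line bundle. The group $\Gamma$ acts on
$E_0$ through $p$ and $w$. Put $E=K\times_\Gamma(E_0\times D(U))$. This maps
equivariantly to $K\times_\Gamma Z_{j+1}$, and
$$
q=\chi(t)\langle v(p),w\rangle+tx
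$$
is an invariant section of $\ell$ on $E$. It is transverse to zero except
along the invariant submanifold $B=\{v=0,\ t=0,\ w=0,\ x=0\}$. Near $B$ we
can use $v,t,w,x$ as normal coordinates, and then
$$
q=|a|^2-|b|^2 \ ,\qquad a=\tfrac12(v+w,t+x) \ ,\quad b=\tfrac12(v-w,t-x) \ .
$$
The involution interchanges the directions $a$ and $b$.

The boundary of $B$ lies over $S(U)$, where the isotropy groups are contained
in $C_j$ and act trivially on $\ell$. So there is a section $f$ of $\ell|_B$
which is transverse to zero, and invariant near $\partial B$. Let $\psi$ be a
function of $|a|^2+|b|^2$ which is $1$ near $B$ and is supported inside a
thin tube around $B$. If $f$ is small, then
$$
H=\{q=\psi f\}\subset E
$$
is a manifold, and its boundary is invariant.

The normal bundle of $H$ is $\ell$, and so is the $x$-direction in $TE$.
Cancel these against each other by the identity of $\ell$. This identifies
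$TH-\Theta$ stably with the pullback of $\xi$ from $P/\Gamma$, equivariantly
on the boundary. In particular, $H$ is spin, and is a cycle.

We claim that $\rho(H)=0$. The part of $H$ outside the tube is invariant, so
it contributes nothing. The part $H_0$ inside the tube is invariant under the
locally defined rotations of $a$ and of $b$. The quotient by these rotations
is a manifold with corners, on which $|a|$ and $|b|$ are collar coordinates
for the faces $\{a=0\}$ and $\{b=0\}$. Choose a metric on the quotient which
is a product in these coordinates, and an orthogonal connection on the normal
bundle of $B$ preserving $q$. Let $\eta$ be a torpedo function: it is smooth
and concave, equal to the sine function near $0$, and constant for large
arguments. Give the $a$- and $b$-spheres the radii
$\varepsilon\eta(|a|/\varepsilon)$ and $\varepsilon\eta(|b|/\varepsilon)$.
These spheres have dimension $\dim W\geq4$, so for small $\varepsilon$ we
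obtain a smooth metric of positive scalar curvature on $H_0$. On
$\partial H_0$ the action of $K$ preserves the structure of the tube. We can
therefore choose the metric on the quotient to be adapted there, and the
connection to be invariant with horizontal $K$-orbits, both being products
near the boundary. The metric on $\partial H_0$ is then adapted, and the
claim follows from Lemma~\ref{l:null}.

The coordinates in $U$ and $w$ define a map from $\partial H$ to the bundle
$U\oplus W$. Its zero set has three parts. One is
$\{w=0,\ t=0,\ |x|=1\}$, with neighborhood
$K\times_\Gamma(P\times D(U\oplus W))$. We identify this with the
neighborhood of $K\times_\Gamma P$ in $\partial M$ given by $(z,u)$. The spin
structures match, after reversing that of $H$ if necessary. We obtain a cycle
$M'=M\cup H$ with $\rho(M')=\rho(M)$.

The other two parts lie at $t=\pm1$, where $x=0$. Their neighborhoods
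$\lambda_\pm\subset\partial M'$ are copies of the manifold $\lambda(M)$, and
their cores consist exactly of the points of $\partial M'$ with isotropy of
order $2^{j+1}$. Since $C_j$ acts trivially on $E_0$, the maps to $U\oplus W$
combine to one which satisfies the first condition for type $(j+1,\Theta)$.

Now consider the second condition. The group $C_j$ acts trivially on $\ell$
and on $W$, so the condition holds wherever the isotropy has order at most
$2^j$. Along the core of $\lambda_\pm$, the prescribed cancellation of $\ell$
is given by $\partial q/\partial x=t$. For $t=1$ this is the one used above.
So the condition holds there, and $\lambda_+$ is the small cycle
$\pm\lambda(M)$. For $t=-1$ the two cancellations differ by the reflection of
$\ell$. To compare them, stabilize $\ell$ to $4\ell$. A generator of
$C_{j+1}$ acts on this as $-1$, with lifts $\pm e_1e_2e_3e_4$ to the Clifford
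algebra, and these anticommute with the lift $e_1$ of the reflection. Hence
along the core of $\lambda_-$ the group $C_{j+1}$ acts on the spin structure
of $\xi$ by its non-trivial real character.

A null-bordism of the small cycle $\lambda_+$ is a cycle $M_+$ of type
$(j+1,\Theta)$ whose boundary contains $\lambda_+$ as a neighborhood of all
points with isotropy of order $2^{j+1}$. Glue $M'$ and $-M_+$ along
$\lambda_+$ to obtain $M_-$. Then $\rho(M)=\rho(M_+)+\rho(M_-)$, and $M_-$
satisfies the conditions for type $(j+1,\Theta)$, except for the character
along the core of $\lambda_-$. The virtual representation $V_{j+2}-d$ of
$\Gamma$ is spin. A generator of $C_{j+1}$ acts on $V_{j+2}$ as a full
rotation, hence as $-1$ on the spin structure. Adding $V_{j+2}-d$ to $\Theta$
thus cancels this character, and has no effect on the smaller isotropy
groups.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:cyclic}]
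We show by descending induction on $j$ that, for every $\Theta$, the image of
$\rho$ on cycles of type $(j,\Theta)$ is finitely generated. For large $j$
the space $Z_j$ is empty, and there is nothing to prove.

The virtual representation $2V_{j+1}-2d$ of $\Gamma/C_j$ is spin, so adding
it to $\Theta$ does not change the cycles. We may therefore assume
$m_{j+1}\geq2$. Let $Q'$ be the framed model for the cycles of type
$(j,\Theta)$ which map to $K\times_\Gamma Z_{j+1}$. As $\Gamma/C_j$ acts
freely on $Z_j\setminus Z_{j+1}$, the cofiber of $Q'\to Q(j,\Theta)$ is
finite by~\eqref{strata}. By Proposition~\ref{p:ko} it is enough to consider
the image of $\ko_*(Q')$.

The construction $\lambda$ takes framed cycles to framed small cycles,
compatibly with bordisms and with maps from the orbit spaces. So it is
induced by a map of spectra from $Q'$ to the suspension of a finite spectrum.
It follows that the kernel of $\lambda$ in $\ko_*(Q')$ has finitely generated
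quotient. It also follows that $\lambda$ commutes with the section $s$ of
Proposition~\ref{p:stolz}. If $y$ lies in this kernel, an odd multiple of
$s(y)$ is thus represented by a cycle to which Lemma~\ref{l:step} applies.
Hence $\rho(y)$ lies in the sum of the images for the types $(j+1,\Theta)$
and $(j+1,\Theta+V_{j+2}-d)$. This completes the induction.

Finally, let $Q$ be the framed model for free cycles over $Y$. Those which
map to $K\times_\Gamma Z$ and have only the sign $+$, or only the sign $-$,
are the cycles of type $(0,0)$ or $(0,\mathfrak k)$. Since $K$ acts freely
outside $K\times_\Gamma Z$, the cofiber of
$Q(0,0)\vee Q(0,\mathfrak k)\to Q$ is finite. So the image of $\rho$ on free
cycles is finitely generated, and we conclude by
Proposition~\ref{p:trade}.
\end{proof}

\section{Removing the stabilization}\label{s:main}

We can now prove our main result.

\begin{thm}\label{t:main}
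For every finite $2$-group $G$ there is an integer $n(G)$ such that for all
closed connected spin manifolds $M$ with fundamental group $G$ and of
dimension $\geq n(G)$ the following are equivalent:
\begin{enumerate}
\item $M$ admits a metric of positive scalar curvature.
\item $M\times J^k$ admits such a metric for some $k$.
\item $\alpha(M)=0$.
\end{enumerate}
\end{thm}

The last two statements are equivalent in all dimensions by~\cite{RS}. What
we have to add is the following finiteness property.

\begin{prop}\label{p:tame}
For every finite group $G$ and every finite $G$-complex $Y$, the space
$Y_{hG}$ is tame.
\end{prop}

Its proof uses the calculation of the derived defect base of Borel
equivariant $\ko$-theory. We need only this consequence.

\begin{prop}[Mathew--Naumann--Noel~\cite{MNN}]\label{p:MNN}
For every finite $2$-group $G$ there is a finite $G$-complex $Y_0$ whose
isotropy groups are cyclic or elementary abelian, such that
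$\ko_*((Y_0\times Y)_{hG})\to\ko_*(Y_{hG})$ is surjective for all
$G$-complexes $Y$.
\end{prop}

\begin{proof}[Proof of Proposition~\ref{p:tame}]
By the transfer we may assume that $G$ is a $2$-group, and by
Proposition~\ref{p:MNN} that all isotropy groups of $Y$ are cyclic or
elementary abelian. Passing to an equivariant regular neighborhood, we may
take $Y$ to be a compact manifold with boundary. Embed $G$ in some $Sp(N)$,
and let $L=Sp(1)^N$. The map
$$
(Sp(N)\times_GY)_{hL}\longrightarrow(Sp(N)\times_GY)_{hSp(N)}\simeq Y_{hG}
$$
is a quaternionic flag bundle, and so is surjective in $\ko$-homology by the
projective bundle theorem. Changing notation, it is therefore enough to show
that $Y_{hL}$ is tame for a compact $L$-manifold $Y$ whose isotropy groups
are cyclic or elementary abelian $2$-groups. The latter lie in the center
$E=\{\pm1\}^N$ of $L$. We argue by induction on the number of non-cyclic
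subgroups of $E$ which have a fixed point.

If this number is zero, all isotropy groups are cyclic. The fixed sets $Y^z$
of the involutions $z\in E$ are then disjoint, and $L$ acts freely outside
them. So it suffices to consider each $Y^z$. Choose a factor $Sp(1)$ in which
$z$ is non-trivial, and let $L'$ be the product of the other factors. Every
non-trivial subgroup of an isotropy group of $Y^z$ contains $z$, so $L'$ acts
freely on $Y^z$. The remaining factor acts on $Y^z/L'$ through $K$, with
cyclic $2$-groups as isotropy groups. By Proposition~\ref{p:cyclic},
$(Y^z)_{hL}$ is tame.

For the inductive step, let $H\subset E$ be a maximal non-cyclic isotropy
group, and let $F=Y^H$. Every point of $F$ has isotropy group $H$. Choose $r$
factors of $L$ such that $H$ projects isomorphically onto the center of their
product. The product $L'$ of the other factors acts freely on $F$, and $K^r$
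acts freely on $F/L'$. By Proposition~\ref{p:elem}, $F_{hL}$ is tame.

Next we choose a real representation $V$ of $L$ with the following
properties:
\begin{enumerate}
\item $V^H=0$.
\item $V^{H'}\neq0$ for all isotropy groups $H'\neq H$ of $Y$.
\item $V|_H$ contains $8\chi_1\oplus8\chi_2\oplus8\chi_3$, for non-trivial
characters $\chi_i$ with $\chi_1\chi_2\chi_3=1$.
\end{enumerate}
To see that this is possible, note that $H'$ does not contain $H$. So there
is a character of $H'E$ which is trivial on $H'$ but not on $H$. An
irreducible representation of $L$ containing this character has an
$H'$-fixed vector, and it has no $H$-fixed vectors because $H$ is central. We
sum these over the finitely many conjugacy classes of $H'$, and add
representations on which $H$ acts by the $\chi_i$.

As $L$ is simply connected, $V$ is spin, and has an Euler class
$e\in\ko^*(BL)$. By the second property $e$ vanishes on each $BH'$. Induction
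over the equivariant cells shows that some power $e^a$ annihilates
$\ko_*(Y_{hL},F_{hL})$.

We claim that the descending chain of submodules $e^b\cap\ko_*(F_{hL})$
becomes stationary. Let $e_i\in\ko^8(BH)$ be the Euler class of $8\chi_i$. In
$\ko^0(BH)=KO^0(BH)$, the class $\beta e_i$ equals $8(1-\chi_i)$ up to a
unit, and $\prod_i(1-\chi_i)=0$. Thus $\beta^3e=0$ on $BH$. Further,
$1+\chi_i$ is a transfer from the kernel of $\chi_i$, where $e_i$ vanishes.
So $\chi_ie=-e$ for all three $i$, and $2e=0$ on $BH$. Inducting over the
cells of $F$, we see that for large $b$ the module $e^b\cap\ko_*(F_{hL})$ is
annihilated by $2^m$ and $\beta^m$, for some $m$.

The elements annihilated by $\beta^m$ form a quotient of
$(\ko/\beta^m)_*(F_{hL})$. The Postnikov tower of $\ko/\beta^m$ and the cell
structure of $F$ are both finite. So our module has a finite filtration by
subquotients of $H_*(BH;\Z/2)$ and $H_*(BH;\Z)$. The first of these is dual
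to a finitely generated $H^*(BL;\Z/2)$-module, and is therefore Artinian as a
graded $\ko^*(BL)$-module. The reduced part of the second embeds in the
first, and $H_0(BH;\Z)$ only contributes finite groups, because $2^m$ acts as
zero. Hence our module is Artinian, which proves the claim.

Suppose the chain is stationary from $b$ on, and let $x\in\ko_*(Y_{hL})$.
Then $e^a\cap x$ is the image of some $y\in\ko_*(F_{hL})$, and
$e^b\cap y=e^{a+b}\cap y'$ for some $y'\in\ko_*(F_{hL})$. The difference of
$x$ and the image of $y'$ is annihilated by $e^{a+b}$. By the Gysin sequence
it comes from $(Y\times S(V^{\oplus(a+b)}))_{hL}$. This space is tame by
induction, since $H$ has no fixed points on the sphere. Therefore $Y_{hL}$ is
tame.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
By Proposition~\ref{p:tame}, the image of $\rho$ in $R_*(BG)_{(2)}$ is a
finitely generated $\Lambda$-module. The elements annihilated by some power
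of $J$ form a finitely generated submodule, which is therefore concentrated
in finitely many degrees. Let $n(G)\geq5$ be larger than all of these.

Assume that $\dim M\geq n(G)$, and that $M\times J^k$ has positive scalar
curvature. Let $x\in\Omega_*(BG)$ be the class of the classifying map of $M$.
Then $J^k\rho(x)=0$, and so $\rho(x)$ has odd order. On the other hand, $x$
is the sum of the class of the constant map and a class in reduced bordism.
The ordinary index of $M$ vanishes, so the first summand is in the kernel of
$\rho$ by~\cite{St1}. The order of the second summand is a power of $2$.
Hence $\rho(x)=0$, and $x$ is represented by a manifold of positive scalar
curvature. By the bordism theorem of Gromov--Lawson and
Rosenberg~\cite{GL,RS2}, $M$ itself has such a metric.
\end{proof}

\begin{cor}
Let $G$ be a finite group whose Sylow subgroups of odd order are cyclic or
elementary abelian. Then Conjecture~\ref{conj} holds for $G$ in all
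sufficiently high dimensions.
\end{cor}
\begin{proof}
If $\alpha(M)=0$, then some $M\times J^k$ has positive scalar curvature, and
so do all its coverings. In high dimensions, the covering of $M$ corresponding
to a Sylow $2$-subgroup then has positive scalar curvature by
Theorem~\ref{t:main}. The universal covering has it by~\cite{St1}, and so do
the coverings corresponding to the odd Sylow subgroups,
by~\cite{Ro,BR,Ha1}. Kwasik--Schultz~\cite{KS} proved that in dimensions
$\geq 5$ positive scalar curvature on all Sylow coverings implies it on $M$.
\end{proof}

In half of the high dimensions we obtain the descent property which, for
$2$-groups, fails in dimension four by~\cite{HKW}.

\begin{cor}
Let $M$ be a closed connected spin manifold whose fundamental group $G$ is a
finite $2$-group, of dimension $n\geq n(G)$ with $n\equiv0$ or $3\pmod4$. If
the universal cover of $M$ admits a metric of positive scalar curvature, then
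so does $M$. For $n\equiv3\pmod4$ both always do.
\end{cor}
\begin{proof}
The group $KO_n(\R G)$ is a sum of copies of $KO_n$, $KU_n$ and $KO_{n+4}$.
For $n\equiv3\pmod4$ it vanishes. For $n\equiv0\pmod4$ it is torsion-free,
whereas the reduced bordism of $BG$ is torsion. So in this case $\alpha(M)$
vanishes if $\hat A(M)$ does, and $\hat A$ is multiplicative in coverings.
\end{proof}

Proposition~\ref{p:tame} also applies to infinite groups, for example to all
right-angled Coxeter groups.

\begin{thm}\label{t:infinite}
Let $\pi$ be a virtually torsion-free group with a cocompact classifying
space for proper actions, all of whose finite subgroups are $2$-groups. There
is an integer $n(\pi)$ such that a closed connected spin manifold $M$ with
fundamental group $\pi$ and of dimension $\geq n(\pi)$ admits a metric of
positive scalar curvature as soon as some $M\times J^k$ does.
\end{thm}
\begin{proof}
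Let $Y$ be the quotient of the classifying space for proper actions by a
torsion-free normal subgroup with finite quotient $G$. Then
$B\pi\simeq Y_{hG}$ is tame. After inverting $2$ we have
$\ko_*(B\pi)\cong\ko_*(Y/G)$, which is finitely generated over
$\Z[\frac12][J]$. Moreover, $\rho$ then vanishes on the kernel of
$\Omega_*(B\pi)\to\ko_*(B\pi)$ by Jung's theorem, see~\cite{Fu}. So the image
of $\rho$ is finitely generated both at $2$ and away from $2$. Its
$J$-power torsion lies in finitely many degrees, and we finish with the
bordism theorem as before.
\end{proof}

\begin{rem}
For the groups in Theorems~\ref{t:main} and~\ref{t:infinite} it follows that
the number of Bott manifolds needed is bounded independently of the manifold
and of its dimension. The restriction to the prime $2$ comes from
Proposition~\ref{p:trade}, which identifies antipodal points in a sphere
bundle. We do not know a substitute for this construction for elements of odd
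order.
\end{rem}

\end{document}
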